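\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newfont{\cyrr}{wncyr10}
\def\Sha{\mbox{\cyrr Sh}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\PP{{\mathcal P}}
\def\QQ{{\mathcal Q}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\OO{{\mathcal O}}
\def\Sel{\mathrm{Sel}}
\def\CT{\mathrm{CT}}
\def\loc{\mathrm{loc}}
\def\N{\mathrm{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Tate--Shafarevich groups of hyperelliptic jacobians]{A positive proportion of odd degree hyperelliptic jacobians have nontrivial Tate--Shafarevich group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $g\ge 2$ be an integer and $n=2g+1$. For a commutative ring $k$ we write $B(k)$ for the set of polynomials
$$f(x)=x^n+c_2x^{n-2}+\dots+c_n,\qquad c_i\in k,$$
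and $\Delta(f)$ for the discriminant of $f$. Suppose that $k$ is a field of characteristic $\ne 2$ and $\Delta(f)\neq0$. Then $y^2=f(x)$ defines a smooth projective curve $C_f$ of genus $g$, with a rational Weierstrass point at infinity. Let $J$ be its jacobian. For $d\in k^*$ we put $f_d(x)=d^nf(x/d)$. The curve $C_{f_d}$ is isomorphic to $dy^2=f(x)$, and its jacobian is the quadratic twist $J^d$ of $J$. We always identify $J^d[2]$ with $J[2]$.

Let $E=k[x]/(f)$ and let $\theta\in E$ be the image of $x$. Recall \cite{Schaefer} that
$$H^1(k,J[2])=\ker\left(\N:E^*/E^{*2}\to k^*/k^{*2}\right).$$
The injective Kummer map $J^d(k)/2J^d(k)\to H^1(k,J[2])$ sends a point $(a,b)$ of $dy^2=f(x)$ with $b\ne0$ to the class of $d(a-\theta)$. It commutes with norms from finite extensions of $k$. The dimension of $J[2](k)$ over $\F_2$ is one less than the number of irreducible factors of $f$. If $k$ is a finite extension of $\Q_p$ then
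\begin{equation}\label{dim}
\dim J^d(k)/2J^d(k)=\dim J[2](k)+
\begin{cases} g\,[k:\Q_2]&\text{if } p=2,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Over a local field, $H^1(k,J[2])$ carries the nondegenerate Tate pairing $\langle\ ,\ \rangle$, and each Kummer image is its own annihilator \cite[Ch.~I, Sect.~2--3]{Milne}.

Every genus $g$ hyperelliptic curve over $\Q$ with a marked rational Weierstrass point is $C_f$ for exactly one $f\in B(\Z)$ such that no prime $p$ satisfies $p^{2i}\mid c_i$ for all $i$. Following \cite{BG}, we order these {\sl odd degree curves} by the height
$$H(f)=\max_i|c_i|^{1/i}.$$
A {\sl positive proportion} of curves means a set of positive lower density. The number of $f\in B(\Z)$ with $H(f)<X$ is asymptotic to $2^{n-1}X^{\kappa}$, where $\kappa=2+3+\dots+n$.

The $2$-Selmer group of $J$ sits in the exact sequence
$$0\to J(\Q)/2J(\Q)\to\Sel_2(J)\to\Sha(J)[2]\to0.$$
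According to a conjecture of B.~Poonen and E.~Rains \cite{PR}, every value of $\dim\Sel_2(J)$ occurs with positive density. Since almost all ranks are expected to be $0$ or $1$, one expects that $\Sha(J)\ne0$ for a positive proportion of curves. M.~Bhargava and B.~Gross \cite{BG} proved that the average order of $\Sel_2(J)$ is at most $3$. Even an average of exactly $3$ does not decide the question: it would allow half of the jacobians to have rank $1$, half to have rank $2$, and $\Sha(J)[2]$ to vanish almost always.

In this paper we settle the question in every genus. We prove (Theorem \ref{main}) that {\sl each of the following holds for a positive proportion of odd degree curves of genus $g$:}
\begin{itemize}
\item $J(\Q)$ {\sl is finite and} $\Sha(J)[2^\infty]\cong(\Z/2\Z)^2$;
\item $\dim\Sha(J)[2]\ge g/2$;
\item $\dim\Sel_2(J)=r$, {\sl where $r\ge0$ is any given integer.}
\end{itemize}
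The results are unconditional. In particular, finiteness of $\Sha$ is not assumed.

Here is the plan. In Section \ref{four} we show that, under a condition at the prime $2$, the Cassels--Tate pairings of the twists of an abelian variety by $\pm1,\pm2$ add up to a pairing induced by a nondegenerate $2$-adic form. In Section \ref{dyadic} we find a $2$-adically open set of odd degree curves that satisfy this condition. In Section \ref{twists} we follow the Selmer group, together with its image at $2$, under twisting by one prime. The main theorem is stated in Section \ref{sha}, where it is also compared with earlier results. Its proof is completed in Section \ref{count}, where we show that a fixed finite set of twisting primes suffices for a positive proportion of curves.

We use the orbit counts of \cite{BG}, the twisting method of B.~Mazur and K.~Rubin \cite{MR}, and A.~Smith's idea \cite{Smith} of adding up the Cassels--Tate pairings of several twists.

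\section{Four quadratic twists}
\label{four}

Let us put
$$\Gamma=\{1,-1,2,-2\}\subset\Q^*/\Q^{*2},\qquad K=\Q_2,\qquad M=K(\sqrt{-1},\sqrt2).$$
For $\gamma\in\Gamma$ let $\chi_\gamma=(-1)^{e_\gamma}$ be the corresponding quadratic character, where $e_\gamma$ takes values in $\F_2$. Then $\sum_{\gamma}e_\gamma=0$.

Let $A$ be a principally polarized abelian variety over a field $k$, which is either $\Q$ or one of its completions. We regard $A^\gamma(\bar k)$ as the group $A(\bar k)$ on which a Galois automorphism $\tau$ acts as $\chi_\gamma(\tau)\tau$. Let $\partial_\gamma$ be the coboundary operator for this action, and $\partial=\partial_1$. For every $1$-cochain $\sigma$ with values in $A[4]$ we have
\begin{equation}\label{cob}
\partial_\gamma\sigma=\partial\sigma+e_\gamma\cup 2\sigma .
\end{equation}

Suppose that $k$ is local. Let $L^\gamma\subset H^1(k,A[2])$ be the Kummer image of $A^\gamma(k)$, and let $\beta$ be a cocycle whose class $x$ lies in all four $L^\gamma$. Then there are points $Z_\gamma\in A(\bar k)$ such that the cochains
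$$\rho_\gamma(\tau)=\chi_\gamma(\tau)\,\tau Z_\gamma-Z_\gamma$$
satisfy $2\rho_\gamma=\beta$. Let us put
\begin{equation}\label{y}
y=\sum_{\gamma\in\Gamma}\rho_\gamma .
\end{equation}
Since $2y=4\beta=0$, the values of $y$ lie in $A[2]$. By \eqref{cob} we have $\partial\rho_\gamma=e_\gamma\cup\beta$, so $y$ is a cocycle.

We say that $A$ is {\sl admissible} over $K=\Q_2$ if it has the following two properties.
\begin{itemize}
\item[(A1)] The four subspaces $L^\gamma$ of $H^1(K,A[2])$ coincide. We then denote them by $L$.
\item[(A2)] $\N_{M/K}A(M)\subset 2A(K)$.
\end{itemize}

\begin{lem}[Key Lemma]
\label{key}
Suppose that $A$ is admissible over $K$. Then
$$\omega(x,x')=\langle y,x'\rangle\qquad(x,x'\in L)$$
is a well-defined nondegenerate bilinear form on $L$.
\end{lem}

\begin{proof}
For fixed $\beta$, the point $Z_\gamma$ is determined up to adding a point $Q$ with $2Q\in A^\gamma(K)$. This changes the class of $y$ by an element of $L^\gamma=L$. If $\beta$ is replaced by $\beta+\partial(2Q)$ with $Q\in A[4]$, then we may add $Q$ to every $Z_\gamma$. This changes $y(\tau)$ by $(\sum_\gamma\chi_\gamma(\tau))\tau Q-4Q=0$. Thus $x\mapsto y$ is a well-defined map
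$$L\to H^1(K,A[2])/L,$$
and it is clearly additive. Since $L$ is its own annihilator, it remains to show that this map is injective.

Suppose that the class of $y$ lies in $L=L^1$. Then $y=\partial Q$ for a point $Q$ with $2Q\in A(K)$. Replacing $Z_1$ by $Z_1-Q$, we may assume that the cocycle $y$ is zero. We have
$$\tau Z_\gamma=\chi_\gamma(\tau)\bigl(Z_\gamma+\rho_\gamma(\tau)\bigr)
=\chi_\gamma(\tau)Z_\gamma+\rho_\gamma(\tau)+e_\gamma(\tau)\beta(\tau).$$
Summing over $\gamma$, we see that $Z=\sum_\gamma Z_\gamma$ satisfies
$$\tau Z=\sum_\gamma\chi_\gamma(\tau)Z_\gamma .$$
The $\chi_\gamma$ are the four characters of $\mathrm{Gal}(M/K)$. Hence $Z\in A(M)$ and $\N_{M/K}(Z)=4Z_1$. The Kummer class of $4Z_1$ is represented by $\partial(2Z_1)=\beta$, so it equals $x$. By (A2), $x=0$.
\end{proof}

If $A$ is defined over $\Q$ then we write $\CT_\gamma$ for the pullback to $\Sel_2(A^\gamma)$ of the Cassels--Tate pairing on $\Sha(A^\gamma)$. We write $\loc_v$ for the restriction of cohomology classes to $\Q_v$, and identify $\frac12\Z/\Z$ with $\F_2$.

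\begin{thm}
\label{sum}
Let $A$ be a principally polarized abelian variety over $\Q$ that is admissible over $\Q_2$. If $s$ and $s'$ lie in $\Sel_2(A^\gamma)$ for all $\gamma\in\Gamma$ then
$$\sum_{\gamma\in\Gamma}\CT_\gamma(s,s')=\omega(\loc_2s,\loc_2s').$$
\end{thm}

\begin{proof}
We use the description of the pairing in terms of the Weil pairing (\cite[Ch.~I, proof of Prop.~6.9]{Milne}, \cite[Sect.~12.2]{PS}). Let $\beta,\beta'$ be cocycles representing $s,s'$, and let $\sigma$ be a cochain with values in $A[4]$ such that $2\sigma=\beta$. Since $H^3(\Q,\bar\Q^*)=0$, there are $2$-cochains $\epsilon_\gamma$ with values in $\bar\Q^*$ (written additively) such that
$$\partial\epsilon_\gamma=\partial_\gamma\sigma\cup\beta'.$$
For each place $v$ choose points $Z_{\gamma,v}$ and cochains $\rho_{\gamma,v}$ as above. Then, independently of all choices,
$$\CT_\gamma(s,s')=\sum_v\mathrm{inv}_v\bigl((\sigma-\rho_{\gamma,v})\cup\beta'-\epsilon_\gamma\bigr).$$
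By \eqref{cob}, $\sum_\gamma\partial_\gamma\sigma=0$. So we may choose the $\epsilon_\gamma$ with $\sum_\gamma\epsilon_\gamma=0$. As $4\sigma=0$, we get
$$\sum_\gamma\CT_\gamma(s,s')=\sum_v\mathrm{inv}_v(y_v\cup\beta'),$$
where $y_v$ is the cocycle \eqref{y} over $\Q_v$.

If $v\neq2$ then some $\gamma_0\in\Gamma\setminus\{1\}$ is a square in $\Q_v$. We may then take $Z_{\gamma\gamma_0,v}=Z_{\gamma,v}$ for all $\gamma$, which gives $y_v=\beta+\beta=0$. The term at $v=2$ is $\omega(\loc_2s,\loc_2s')$.
\end{proof}

\begin{rem}
The cancellation of the global cochains in this proof is of the kind used in \cite{Smith}; see \cite{MS} for a general formalism. In \cite{Smith} the variation of the pairing is expressed by Frobenius elements in a governing field, which depends on the curve. The point of admissibility is that it forces the sum to be nonzero for a local reason, so that no information on a governing field is needed.
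\end{rem}

\section{Hyperelliptic curves over $\Q_2$}
\label{dyadic}

We keep the notation $K$ and $M$, and put $F=K(\sqrt2)$. All elements of $\Gamma$ are norms from $F$, while $5$ is not. Since $M$ is the field of $8$th roots of unity over $K$,
\begin{equation}\label{norm}
\N_{M/K}(M^*)=2^{\Z}(1+8\Z_2)\subset F^{*2}.
\end{equation}

\begin{rem}
\label{near}
Let $f$ be a monic separable polynomial over $\Q_\ell$ and $E=\Q_\ell[x]/(f)$. The map that sends an element of $E$ to its characteristic polynomial has nonzero Jacobian determinant at $\theta$. Therefore every monic $h$ of the same degree that is close to $f$ is the characteristic polynomial of an element $\theta_h\in E$ close to $\theta$. This identifies $\Q_\ell[x]/(h)$ with $E$.
\end{rem}

\begin{thm}
\label{example}
There is a residue class $U\subset B(\Z_2)$ modulo a power of $2$ such that $\Delta$ is nonzero and has constant valuation on $U$, and such that for all $f\in U$ the jacobian of $C_f$ is admissible with $\dim L=2g$.
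\end{thm}

\begin{proof}
Let $a_i=5i^2$ for $1\le i\le g$, and let $\eta\in K^*$ be small. We first consider
$$f(x)=x\prod_{i=1}^g\bigl((x-a_i)^2-2\eta^2\bigr).$$
Here $E=K\times F^g$ and $\theta=(0,a_1+\eta\sqrt2,\dots,a_g+\eta\sqrt2)$. Omitting the first factor, we get
$$H^1(K,J[2])=(F^*/F^{*2})^g,\qquad H^1(M,J[2])=(M^*/M^{*2}\times M^*/M^{*2})^g.$$
By \eqref{dim}, $\dim L^\gamma=2g$ and $\dim J(M)/2J(M)=6g$.

Let $K'/K$ be an extension of even degree, and let $t\in K'$ be such that $5\gamma(t^2-2)\in K'^{*2}$. As $\eta\to0$,
$$\eta^{-2}f(a_i+\eta t)\longrightarrow a_i(t^2-2)\prod_{j\ne i}(a_i-a_j)^2 .$$
So, for small $\eta$, the curve $\gamma y^2=f(x)$ has a $K'$-point $P_{i,t}$ with abscissa $a_i+\eta t$. The components of its Kummer class lie in $(K'\otimes_KF)^*$ modulo squares. The $i$th one is $\gamma\eta(t\otimes1-1\otimes\sqrt2)$, and for $j\neq i$ the $j$th one is $\gamma(a_i-a_j)$. Since $[K':K]$ is even, the Kummer class of $\N_{K'/K}(P_{i,t})\in J^\gamma(K)$ is
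\begin{equation}\label{class}
(1,\dots,1,m_t(\sqrt2),1,\dots,1),
\end{equation}
where $m_t$ is the characteristic polynomial of $t$ for $K'/K$, and $m_t(\sqrt2)$ stands in the $i$th place. Only finitely many $t$ will be needed, so one small $\eta$ serves for all of them.

Let us prove (A1). For $c\in K$ let $t$ be a root of
$$T^2-2-5\gamma(cT+1)^2 .$$
This polynomial is quadratic and irreducible, because $5\gamma$ is not a norm from $F$. We may therefore take $K'=K(t)$, and we obtain
$$m_t(\sqrt2)=\frac{-5\gamma(c\sqrt2+1)^2}{1-5\gamma c^2}\equiv-5\gamma(1-5\gamma c^2)\pmod{F^{*2}}.$$
As $c$ varies, the right hand side runs through all square classes of $K^*$ that are norms from $K(\sqrt{5\gamma})$. These form a subgroup of index $2$ that does not contain $2$. Since $2$ is a square in $F$, the image of this subgroup in $F^*/F^{*2}$ is the whole image $\Lambda$ of $K^*$, which has dimension $2$. By \eqref{class}, $L^\gamma\supset\Lambda^g$. Comparing dimensions, we get $L^\gamma=\Lambda^g$ for every $\gamma$.

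Let us prove (A2). Take $K'=M$ and $\gamma=1$, and note that $5$ is not a square in $M$. For $u\in M^*$ put
$$z=\frac{2\sqrt2}{5u^2-1},\qquad t=z+\sqrt2 .$$
Then $t+\sqrt2=5u^2z$, so $5(t^2-2)=(5uz)^2$. The Kummer class of $P_{i,t}$ over $M$ has $i$th pair $(\eta z,5\eta z)$ and, for $j\ne i$, has $j$th pair $(a_i-a_j,a_i-a_j)$.

Fix $i$ and divide the classes that correspond to two values of $u$. We obtain all classes supported on the $i$th pair and equal there to $(w,w)$, where $w$ is a norm from $M(\sqrt5)$. Since $\dim M^*/M^{*2}=6$, these classes span a space of dimension $5g$ as $i$ varies. The map that replaces each pair by the ratio of its entries kills this space, and it sends the classes of $P_{1,t},\dots,P_{g,t}$ to $g$ independent vectors. Hence the points $P_{i,t}$ span a space of dimension $6g$, that is, all of $J(M)/2J(M)$.

Now $m_t(\sqrt2)$ is the product of $\sqrt2-\tau t$ over $\tau\in\mathrm{Gal}(M/K)$. This factor is $-\tau z$ if $\tau$ fixes $\sqrt2$, and $-\tau(5u^2z)$ otherwise. Therefore
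$$m_t(\sqrt2)=25\,\N_{M/K}(z)\,\overline{\N_{M/F}(u)}^{\,2},$$
where the bar is the conjugation of $F/K$. By \eqref{norm}, this is a square in $F$. By \eqref{class}, $\N_{M/K}(P_{i,t})\in2J(K)$, which proves (A2).

The argument used only the algebra $E$ and the square classes of $f(a)$ and $a-\theta$ for finitely many $a$ in finite extensions of $K$. By Remark \ref{near}, it applies to all monic polynomials close to $f$. Finally, a translation of $x$ followed by a substitution $f\mapsto f_{4^m}$ moves $f$ into $B(\Z_2)$ without changing the curve. A small residue class around the resulting polynomial is the desired $U$.
\end{proof}

\section{Selmer groups of twists}
\label{twists}

Let $W$ be the lattice $\Z^n$ whose Gram matrix has $1$'s on the antidiagonal and $0$'s elsewhere. A class $\alpha\in H^1(k,J[2])$ gives the quadratic space $E_\alpha$, which is $E$ with the bilinear form
$$(\lambda,\mu)\mapsto\mathrm{Tr}_{E/k}\bigl(\alpha\lambda\mu/f'(\theta)\bigr).$$
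It has the same determinant as $W$ modulo squares. We call $\alpha$ {\sl split} if $E_\alpha\cong W\otimes k$. The Kummer image of $J(k)$ consists of split classes \cite[Sect.~5--6]{BG}. The same holds for every $J^d(k)$, because $f_d'(d\theta)=d^{2g}f'(\theta)$.

\begin{rem}
\label{hasse}
If a class over $\Q$ is split at all places except possibly one prime, then it is split over $\Q$. This follows from the product formula for Hasse invariants and the Hasse--Minkowski theorem.
\end{rem}

We call a prime $p$ {\sl auxiliary} if $p>n$ and $p\equiv1\bmod8$. For each such $p$ we fix $\bar f_p\in B(\F_p)$ that is the product of a linear polynomial and an irreducible polynomial of degree $2g$. For a finite set $\PP$ of auxiliary primes, let $\FF(\PP)$ be the set of all $f\in B(\Z)$ such that
\begin{itemize}
\item $f$ lies in the class $U$ of Theorem \ref{example} and has exactly one real root;
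\item $f\equiv\bar f_p\bmod p$ for all $p\in\PP$;
\item $\Delta(f)$ is not divisible by the square of an odd prime.
\end{itemize}
In the rest of this section $f\in\FF(\PP)$, and $d$ is a product (possibly empty) of distinct primes of $\PP$. We write $L_v^{\gamma d}$ for the Kummer image of $J^{\gamma d}(\Q_v)$.

\begin{lem}
\label{local}
Let $\gamma\in\Gamma$.
\begin{itemize}
\item[(i)] $L_\infty^{\gamma d}=0$ and $L_2^{\gamma d}=L$.
\item[(ii)] If $\ell$ is an odd prime not dividing $d$, then $L_\ell^{\gamma d}$ is the group of unramified classes.
\item[(iii)] If $p\in\PP$ then $H^1(\Q_p,J[2])$ has dimension $2$ and contains at most one split ramified class. If $p\mid d$ then $L_p^{\gamma d}$ is the line spanned by such a class.
\end{itemize}
In particular, the group $S^d:=\Sel_2(J^{\gamma d})\subset H^1(\Q,J[2])$ does not depend on $\gamma$.
\end{lem}

\begin{proof}
Since $f$ has one real root, $H^1(\R,J[2])=0$. Since $d$ is a square in $\Q_2$, the rest of (i) is (A1).

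In (ii) the discriminant of $f_{\gamma d}$ has valuation at most $1$ at $\ell$. So the curve has a regular model with geometrically integral special fiber, and the N\'eron model of its jacobian has connected special fiber. It follows that the Kummer image is the unramified subgroup; see also \cite[Sect.~4]{Stoll}.

In (iii) we have $E\otimes\Q_p=\Q_p\times E'$, with $E'$ unramified of degree $2g$, and $H^1(\Q_p,J[2])=E'^*/E'^{*2}$. The two ramified classes are $pu$, where $u$ is a unit of $E'$. The corresponding quadratic space is the orthogonal sum of a unimodular line and $p$ times a unimodular form $q_u$ of rank $2g$. It can be split only if the reduction of $q_u$ is hyperbolic. Since $\det q_u=\N(u)\det q_1$, and a nonsquare unit has nonsquare norm, this happens for at most one of the two classes.

Suppose that $p\mid d$. Choose $a\in\Z_p$ close to the $\Q_p$-rational root of $f$ and such that $\gamma df(a)$ is a nonzero square. Then $\gamma d(a-\theta)$ lies in $L_p^{\gamma d}$ and has odd valuation in $E'$. By \eqref{dim}, it spans $L_p^{\gamma d}$.
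\end{proof}

Let $R^d\supset S^d$ be the finite group of all $t\in H^1(\Q,J[2])$ with $\loc_vt\in L_v^d$ for every $v\ne2$. If a class $t$ is unramified at $p\in\PP$, then we write $t(p)\in\F_2$ for its image in the unramified line of $H^1(\Q_p,J[2])$.

We will use the following consequence of Poitou--Tate duality \cite[Ch.~I, Th.~4.10]{Milne}: {\sl the image under $\loc_w$ of the group of classes that lie in $L_v^d$ at all places $v\neq w$ is its own annihilator.}

\begin{lem}
\label{step}
Suppose that $p\in\PP$ does not divide $d$.
\begin{itemize}
\item[(i)] If $t(p)\ne0$ for some $t\in S^d$, then $\dim S^{dp}=\dim S^d-1$.
\item[(ii)] Let $x\in L$, and suppose that $t(p)=\langle x,\loc_2t\rangle$ for all $t\in R^d$. Then $S^{dp}=S^d\oplus\F_2\,s$ for a nonzero class $s$ with $\loc_2s=x$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{local}, $L_v^d=L_v^{dp}$ for all $v\ne p$. Let $S^+$ be the group of classes that satisfy these conditions at all $v\ne p$, and let $S^-$ be the kernel of $\loc_p$ on $S^+$. By duality, $\loc_p(S^+)$ is a line. By Remark \ref{hasse}, its generator is split. So this line is one of the two distinct lines $L_p^d$ and $L_p^{dp}$. In the first case $S^d=S^+$ and $S^{dp}=S^-$. In the second case $S^d=S^-$ and $S^{dp}=S^+$. This proves (i).

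In (ii) we are in the second case, because $L$ is isotropic. Take $s'\in S^{dp}\setminus S^d$ and $t\in R^d$. The local pairings of $s'$ and $t$ add up to zero, and they vanish outside $\{2,p\}$. Since $s'$ is ramified at $p$, the pairing at $p$ equals $t(p)$. Hence
$$\langle\loc_2s',\loc_2t\rangle=t(p)=\langle x,\loc_2t\rangle\qquad\forall\ t\in R^d.$$
By duality, $\loc_2s'-x=\loc_2t_0$ for some $t_0\in R^d$. The left hand side lies in $L$, so $t_0\in S^d$. Now take $s=s'-t_0$.
\end{proof}

\begin{rem}
Changing the Selmer rank by twisting at one prime is the method of \cite{MR}. It was extended to hyperelliptic jacobians by M.~Yu \cite{Yu}. In those papers the curve is fixed and the prime is supplied by the Chebotarev density theorem. We will need primes that are bounded independently of the curve.
\end{rem}

\section{Tate--Shafarevich groups}
\label{sha}

The following assertion will be proved in Section \ref{count}.

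\begin{thm}
\label{prescribe}
Let $r\ge0$. There are a finite set $\PP$ of auxiliary primes and a subset $\GG\subset\FF(\PP)$ with
$$\liminf_{X\to\infty}X^{-\kappa}\,\#\{f\in\GG\mid H(f)<X\}>0$$
that have the following property. For every $f\in\GG$ and all $x_1,\dots,x_r\in L$ there is a product $d$ of distinct primes of $\PP$ such that $S^d$ has a basis $s_1,\dots,s_r$ with $\loc_2s_j=x_j$ for all $j$.
\end{thm}

\begin{thm}
\label{main}
Let $g\ge2$ and $r\ge0$. Each of the following conditions holds for a positive proportion of the odd degree hyperelliptic curves of genus $g$ over $\Q$.
\begin{itemize}
\item[(i)] $J(\Q)$ is finite and $\Sha(J)[2^\infty]\cong(\Z/2\Z)^2$.
\item[(ii)] The Cassels--Tate pairing on $\Sha(J)[2]$ has rank at least $g/2$. In particular, $\dim\Sha(J)[2]\ge g/2$.
\item[(iii)] $\dim\Sel_2(J)=r$.
\end{itemize}
\end{thm}

\begin{proof}
We apply Theorem \ref{prescribe} with $2$, $2g$ and $r$ classes respectively. Let $f\in\GG$. We first show that one of the twists $J^{\gamma d}$ satisfies the condition in question. For (iii) this is immediate.

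Since $d$ is a square in $\Q_2$, there is an isomorphism $J^d\cong J$ over $\Q_2$ that is the identity on $2$-torsion. So $J^d$ is admissible, with the same $L$ and $\omega$ as $J$. By Lemma \ref{local} and Theorem \ref{sum} applied to $A=J^d$,
\begin{equation}\label{total}
\sum_{\gamma\in\Gamma}\CT_\gamma(s,s')=\omega(\loc_2s,\loc_2s')\qquad\forall\ s,s'\in S^d.
\end{equation}

For (ii), let $x_1,\dots,x_{2g}$ be a basis of $L$. By Lemma \ref{key}, the right hand side of \eqref{total} is a form of rank $2g$. So one of the four forms on the left has rank at least $g/2$.

For (i), choose $x_1,x_2$ with $\omega(x_1,x_2)\ne0$. Then $\CT_\gamma(s_1,s_2)\ne0$ for some $\gamma$. The Cassels--Tate pairing of the jacobian of a curve with a rational point is alternating \cite{PS}. Hence $\CT_\gamma$ is nondegenerate on the plane $S^d=\Sel_2(J^{\gamma d})$. Since it is pulled back from $\Sha(J^{\gamma d})$, we get
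$$J^{\gamma d}(\Q)/2J^{\gamma d}(\Q)=0,\qquad\Sha(J^{\gamma d})[2]\cong(\Z/2\Z)^2.$$
An element of $\Sha[2]\cap2\Sha$ pairs trivially with $\Sha[2]$ and is therefore zero. So $\Sha(J^{\gamma d})$ has no element of order $4$, and $J^{\gamma d}$ satisfies (i).

It remains to count the curves $C_{f_{\gamma d}}$. The integer $\gamma d$ ranges over a finite set that does not depend on $f$, and the height of $C_{f_{\gamma d}}$ is at most $|\gamma d|H(f)$. Suppose that $f,h\in\GG$ give the same marked curve for the same $\gamma d$. Then $h=f_{u^2}$ with $u\in\Q^*$, so $\Delta(h)=u^{2n(n-1)}\Delta(f)$. The two discriminants have the same valuation at $2$ and valuation at most $1$ at every odd prime. Hence $u=\pm1$ and $h=f$. Thus for all large $X$ we obtain $\gg X^\kappa$ distinct curves of height less than $X$, out of $O(X^\kappa)$ in all.
\end{proof}

\begin{rem}
\begin{itemize}
\item[(i)] For hyperelliptic curves without a marked point, nontrivial elements of $\Sha(J)$ were found with positive density by Poonen and Stoll \cite{PS} (in even genus) and by Bhargava, Gross and Wang \cite{BGW}. Both arguments rest on the absence of rational divisors of degree $1$, so they do not apply to odd degree curves.
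\item[(ii)] For elliptic curves, Bhargava and Shankar \cite{BS4} showed that a positive proportion of $2$-Selmer elements have nonzero image in $\Sha$, by comparing the average orders of $\Sel_2$ and $\Sel_4$. To our knowledge no such count of $\Sel_4$ is available for $g\ge2$. Theorem \ref{sum} takes its place here.
\item[(iii)] A twist by a bounded integer, namely $-1$, was used by Wong \cite{Wong} and by Bhargava and Shankar \cite{BS3} to control root numbers for a positive proportion of elliptic curves.
\end{itemize}
\end{rem}

\begin{rem}
One expects arbitrarily large $\Sha(J)[2]$ to occur with positive density for each fixed $g$. Our argument does not give this, because the form $\omega$ has rank only $2g$.
\end{rem}

\section{Counting orbits}
\label{count}

Let $G=\mathrm{SO}(W)$ act by conjugation on the space $V$ of self-adjoint operators on $W$ of trace zero. Note that $\dim V-\dim G=n-1$. We need the following results of Bhargava and Gross.

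\begin{itemize}
\item[(BG1)] Let $k$ be a field of characteristic $\neq2$, and let $f\in B(k)$ be separable. The $G(k)$-orbits in $V(k)$ with characteristic polynomial $f$ correspond bijectively to the split classes $\alpha\in H^1(k,J[2])$. The orbit of $\alpha$ is that of multiplication by $\theta$ on $E_\alpha\cong W\otimes k$, and its stabilizer is $J[2]$ \cite[Sect.~4--5]{BG}.
\item[(BG2)] If $\ell$ is odd and $f\in B(\Z_\ell)$ has $\Delta(f)\ne0$, then the orbit of every class in the Kummer image of $J(\Q_\ell)$ meets $V(\Z_\ell)$ \cite[Sect.~8]{BG}.
\item[(BG3)] There is a constant $c$, depending only on $g$, with the following property. Let $Y\subset V(\Z)$ be a $G(\Z)$-stable set that is defined by finitely many congruences and has density $\mu$. Consider the $G(\Z)$-orbits in $Y$ whose characteristic polynomial is separable, has one real root and has height less than $X$, and whose class in $H^1(\Q,J[2])$ is nonzero. Their number is at most $(c\mu+o(1))X^\kappa$ as $X\to\infty$ \cite[Sect.~10]{BG}.
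\end{itemize}

Multiplying an operator by a scalar $d$ replaces $f$ by $f_d$ and does not change the class. Also, a $G(\Q)$-orbit that meets $V(\Z_\ell)$ over $\Q_\ell$ for every $\ell$ meets $V(\Z)$. Indeed, an operator in such an orbit preserves a unimodular lattice of signature $(g+1,g)$, and every such lattice is isometric to $W$. Since $n$ is odd, the isometry may be taken to have determinant $1$.

\begin{lem}
\label{density}
There is $c_0>0$ such that for every finite set $\PP$ of auxiliary primes
$$\lim_{X\to\infty}X^{-\kappa}\,\#\{f\in\FF(\PP)\mid H(f)<X\}\ \ge\ c_0\prod_{p\in\PP}p^{1-n}.$$
\end{lem}

\begin{proof}
Order all monic integer polynomials $x^n+a_1x^{n-1}+\dots+a_n$ by $\max|a_i|^{1/i}$. By \cite[Sect.~4]{BSW}, the upper density of those whose discriminant is divisible by $\ell^2$ for some prime $\ell>z$ tends to $0$ as $z\to\infty$. The same is then true in $B(\Z)$. Indeed, the map $(f,a)\mapsto f(x+a)$, on pairs with $H(f)<X$ and $a\in\Z$, $|a|<X$, is injective, preserves discriminants, and takes values of height $O(X)$.

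Let $\lambda_\ell$ be the measure of the set of $f\in B(\Z_\ell)$ with $\ell^2\nmid\Delta(f)$. It is positive, because one of $x^n-1$ and $x^n-x$ is separable modulo $\ell$. The estimate above shows that $\prod_\ell\lambda_\ell>0$. Together with the Chinese remainder theorem, it also shows that our limit equals
$$c_1\prod_{p\in\PP}p^{1-n}\prod_{\ell\notin\PP\cup\{2\}}\lambda_\ell ,$$
where $c_1>0$ accounts for the class $U$ and the condition on real roots.
\end{proof}

\begin{lem}
\label{denominator}
Let $\ell$ be a prime and $Y\subset B(\Z_\ell)$ a compact set on which $\Delta$ does not vanish. Then there is an integer $a\geq 0$ such that every $G(\Q_\ell)$-orbit with characteristic polynomial in $Y$ meets $\ell^{-a}V(\Z_\ell)$.
\end{lem}

\begin{proof}
Fix $f\in Y$. For $h$ close to $f$, let $\theta_h\in E$ be as in Remark \ref{near}. Then $h'(\theta_h)/f'(\theta)$ is a square in $E$. By (BG1), the orbits with characteristic polynomial $h$ are represented by multiplication by $\theta_h$ on the finitely many split spaces $E_\alpha$ attached to $f$. These operators stay bounded for $h$ near $f$. The lemma follows by compactness.
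\end{proof}

Let $\QQ\subset\PP$ and $f\in\FF(\PP)$. We write $\OO_\QQ(f)$ for the set of nonzero split classes in $H^1(\Q,J[2])$ whose orbit over $\Q_\ell$ meets $V(\Z_\ell)$ for every prime $\ell\notin\QQ\cup\{2\}$. If $d$ is a product of distinct primes of $\QQ$, then Remark \ref{hasse} and (BG2), applied to $f_d$, give
\begin{equation}\label{inclusion}
R^d\setminus\{0\}\subset\OO_\QQ(f).
\end{equation}

\begin{lem}
\label{equi}
Every $t\in\OO_\QQ(f)$ is unramified at all primes of $\PP\setminus\QQ$. For each $\QQ$ there is a constant $C_\QQ$ such that, for every $\PP\supset\QQ$ and every function $\varepsilon:\PP\setminus\QQ\to\F_2$, the number
$$\#\{t\in\OO_\QQ(f)\mid t(p)=\varepsilon(p)\ \ \forall\ p\in\PP\setminus\QQ\}$$
has upper average at most $C_\QQ\,2^{-\#(\PP\setminus\QQ)}$ over $f\in\FF(\PP)$ ordered by height.
\end{lem}

\begin{proof}
Apply Lemma \ref{denominator} to $U$ and to the residue classes $\bar f_p$ for $p\in\QQ$. We get a positive integer $N$, depending only on $\QQ$ and divisible only by primes of $\QQ\cup\{2\}$, such that the orbit of every $t\in\OO_\QQ(f)$ contains an operator $T$ with $NT\in V(\Z)$. The characteristic polynomial of $NT$ is $f_N$, of height $NH(f)$. Distinct pairs $(f,t)$ give distinct $G(\Z)$-orbits.

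Let $p\in\PP\setminus\QQ$. Then $T\in V(\Z_p)$, and $\Z_p[x]/(f)$ is a product of unramified discrete valuation rings. So $T$ makes $W\otimes\Z_p$ a free module of rank one over this ring. As $W$ is unimodular, the class of $T$ is represented by a unit $\alpha$, and is therefore unramified. The class of $T\bmod p$ is $\alpha\bmod p$. By Hensel's lemma, the value $t(p)$ determines the $G(\F_p)$-orbit of $T\bmod p$. By (BG1), the density of this orbit in $V(\F_p)$ is
$$\frac{\#G(\F_p)}{2\,p^{\dim V}}\le\frac12\,p^{1-n}.$$
By (BG3), the number of pairs $(f,t)$ in question with $H(f)<X$ is at most
$$\Bigl(cN^\kappa\prod_{p\in\PP\setminus\QQ}\tfrac12\,p^{1-n}+o(1)\Bigr)X^\kappa .$$
By Lemma \ref{density}, we may take $C_\QQ=c\,c_0^{-1}N^\kappa\prod_{p\in\QQ}p^{n-1}$.
\end{proof}

\begin{rem}
Lemma \ref{equi} is a variant of the equidistribution theorem for Selmer elements \cite[Th.~12.4]{BG}. It is only an upper bound, but it allows classes that are not soluble at $2$, as Lemma \ref{step}(ii) requires.
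\end{rem}

\begin{proof}[Proof of Theorem \ref{prescribe}]
Choose an integer $r_0\ge1$ with $2^{r_0}\ge4C_\emptyset$, and put $m=r_0+r$. We choose disjoint finite sets $\PP_1,\dots,\PP_m$ of auxiliary primes one after another. Put $\QQ_i=\PP_1\cup\dots\cup\PP_{i-1}$, and take $\PP_i$ so large that
$$\frac{C_{\QQ_i}}{\sqrt{\#\PP_i}}\le\frac1{4m}.$$
Let $\PP$ be the union of all $\PP_i$. For $f\in\FF(\PP)$ let us put
$$b_i(t)=\frac1{\#\PP_i}\sum_{p\in\PP_i}(-1)^{t(p)},\qquad
D_i(f)=\sum_{t\in\OO_{\QQ_i}(f)}|b_i(t)| .$$
The mean of $j$ independent uniform signs has expected absolute value at most $1/\sqrt j$. Summing the bound of Lemma \ref{equi} over all $\varepsilon$, we see that the upper average of $D_i$ on $\FF(\PP)$ is at most $1/(4m)$. In the same way, the upper average of $\#\OO_\emptyset(f)$ is at most $C_\emptyset$.

Let $\GG$ be the set of $f\in\FF(\PP)$ such that
$$\#\OO_\emptyset(f)<2^{r_0},\qquad D_i(f)<1\quad\forall\ i=1,\dots,m.$$
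By Markov's inequality, $\GG$ has lower density at least $1/2$ in $\FF(\PP)$. By Lemma \ref{density}, it is as large as required.

Fix $f\in\GG$. Let $d$ be a product of distinct primes of $\QQ_i$, and let $\lambda:R^d\to\F_2$ be any linear form. By \eqref{inclusion}, the proportion of primes $p\in\PP_i$ with $t(p)=\lambda(t)$ for all $t\in R^d$ is
$$\frac1{\#R^d}\sum_{t\in R^d}(-1)^{\lambda(t)}b_i(t)\ \ge\ \frac{1-D_i(f)}{\#R^d}\ >\ 0 .$$
So every linear form on $R^d$ is $t\mapsto t(p)$ for some $p\in\PP_i$.

We now start with $d=1$, and at the $i$th step multiply $d$ by at most one prime of $\PP_i$. By \eqref{inclusion}, $\dim S^1\le r_0$. For $i\le r_0$ we do nothing if $S^d=0$. Otherwise we choose $p\in\PP_i$ whose linear form is nonzero on $S^d$. By Lemma \ref{step}(i), after $r_0$ steps we have $S^d=0$.

For $i=r_0+j$ with $1\le j\le r$, we choose $p\in\PP_i$ whose linear form on $R^d$ is $t\mapsto\langle x_j,\loc_2t\rangle$. By Lemma \ref{step}(ii), this step adds to $S^d$ one basis element $s_j$ with $\loc_2s_j=x_j$. After $m$ steps we arrive at the desired $d$.
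\end{proof}

\end{document}
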